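\documentclass[reqno]{amsart}
\usepackage{amssymb}

\renewcommand\theenumi{\roman{enumi}}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\lie{\mathfrak}
\newcommand\ca{\mathcal}
\newcommand\ti{\tilde}
\newcommand\tlambda{{\tilde\lambda}}
\newcommand\inv{^{-1}}
\newcommand\N{\mathbb N}
\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\F{\mathbb F}
\newcommand\one{\mathbf 1}
\newcommand\SU{\operatorname{\mathbf{SU}}}
\newcommand\GL{\operatorname{\mathbf{GL}}}
\newcommand\Tr{\operatorname{Tr}}
\newcommand\lead{\operatorname{lead}}
\newcommand\hgt{\operatorname{ht}}

\title[Branching multiplicities and lattice points]{Branching
multiplicities, lattice points, and the Frobenius trace}
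\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An irreducible module of a subgroup can occur in an irreducible module
of a compact Lie group $K$ only if the two highest weights lie in the
moment cone and in a certain lattice.  We prove, for every semisimple
subgroup, that these conditions are sufficient at distance $(\dim K)^7$
or more from the boundary of the cone.  Moreover, every multiplicity
lies between two nearby values of Heckman's volume function.  The same
holds for Kronecker coefficients with a bounded number of rows.  The
reason is that every branching rule agrees, up to an explicit shift,
with the count of lattice points in a convex body.  On the boundary we
find the opposite behaviour: arbitrary integer programs occur, and the
least stretching factor can be exponentially large.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

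Let $f\colon\ti K\to K$ be a homomorphism of compact connected Lie
groups with finite kernel.  For a pair of dominant weights
$\xi=(\tlambda,\lambda)$ write $m(\xi)$ for the multiplicity of the
irreducible $\ti K$-module $\ti V_\tlambda$ in the irreducible
$K$-module $V_\lambda$.  We are concerned with two questions.

\begin{enumerate}
\item\label{item;which}
For which $\xi$ is $m(\xi)$ nonzero?
\item\label{item;size}
How large is it?
\end{enumerate}

Both have classical answers in the limit of large weights.  If
$m(\xi)\ne0$, then $\xi$ belongs to the \emph{moment cone} $\Delta$,
which consists of the pairs for which the coadjoint orbit of $\tlambda$
lies in the projection of the coadjoint orbit of $\lambda$.  It also
belongs to an explicit lattice $L$.  Heckman \cite{H} showed that along
an interior ray $m$ is asymptotic to a piecewise polynomial volume
function $v$.  Berenstein and Sjamaar \cite{BS} determined the
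inequalities of $\Delta$ for all pairs of groups, and Ressayre \cite{R}
reduced them to a minimal system.

Berenstein and Sjamaar single out \eqref{item;which} as much harder than
its asymptotic version, and they ask when the necessary conditions are
sufficient.  Let us call a point of $\Delta\cap L$ with $m(\xi)=0$ a
\emph{hole}.  Holes are absent for tensor products of the unitary groups,
by Knutson and Tao \cite{KT}, and of the even spin groups, by a recent
preprint \cite{OAI}.  For tensor products of any group a fixed stretching
factor removes them \cite{KM,BK}.  Tensor products and Levi subgroups
also have exact polyhedral formulas \cite{BZ}.  None of this extends to
general pairs.  For Kronecker coefficients, which belong to the pair
$\SU(a)\times\SU(b)\to\SU(ab)$, even a weak form of saturation proposed
by Mulmuley \cite{Mu} is false \cite{BOR}, and question
\eqref{item;which} is NP-hard \cite{IMW}.  What is known in general
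follows from a theorem of Khovanskii \cite{Kh}: some translate of
$\Delta$ is free of holes.  The translation depends on the generators of
the semigroup $\{m\ne0\}$, and to our knowledge no polynomial bound for it
was available.

We answer both questions for all semisimple $\ti K$, outside a boundary
layer of polynomial thickness.  There is an explicit $\sigma\in L$ of
size at most $(\dim K)^7$ such that $\sigma+\Delta$ contains no holes and
\begin{equation}\label{equation;intro}
v(\xi-\sigma)\le m(\xi)\le v(\xi+\sigma)\qquad\text{for all $\xi\in L$}.
\end{equation}
Thus, away from the boundary, the inequalities of \cite{BS} decide which
modules occur, and Heckman's function gives their multiplicities with a
controlled relative error.  Okounkov's log-concavity conjecture
\cite{O2}, which is false as it stands \cite{CDW}, becomes true for all
these pairs after a shift by $2\sigma$.  We prove the same results for
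Kronecker coefficients of three partitions with at most $\ell$ rows, with
a shift of $O(\ell^{10})$ boxes.

Behind \eqref{equation;intro} is a statement that holds for every
$\ti K$.  Okounkov \cite{O1} attached convex bodies to multiplicity
spaces, and their volumes give the asymptotic multiplicities; see also
\cite{KK}.  We show that \emph{every} lattice point of such a body
accounts for a highest weight vector, once $\lambda$ is shifted by a
multiple of $\rho$ that does not depend on the subgroup.  The proof
extracts a $p$-th root of a highest weight vector by means of the
Frobenius trace.  The effect of the trace on leading monomials is familiar
from work of Knutson \cite{Kn}.  Its use for producing sections is in the
spirit of Demailly's Seshadri criterion \cite{D} and of the
characteristic $p$ version due to Musta\c t\u a and Schwede \cite{MS}.
For Littlewood-Richardson coefficients, a comparison with volumes on a
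translate of the cone was obtained from hives by Narayanan \cite{N}.  For
general pairs, Duflo and Vergne \cite{DV} express $v$ as a local average
of $m$.  This is another way to compare the two functions, which we do
not use.

Finally we show that the layer cannot be traded for a polynomial
stretching factor.  The number of solutions of any system of linear
equations with coefficients $0$ and $1$ is a stretched Kronecker
coefficient.  In particular there are triples with $O(t^4)$ boxes whose
$k$-th multiple occurs exactly when $2^t$ divides $k$.

We do not decide which points inside the layer are holes.  Our exponents
are surely not optimal, and we do not know whether the convex bodies are
polytopes.

Section \ref{section;coordinates} constructs the convex bodies.  The
results are stated in Section \ref{section;main}.  Those on general pairs
are proved in Section \ref{section;frobenius} and those on Kronecker
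coefficients in Section \ref{section;examples}.  Appendix
\ref{section;notation} lists the notation.

\section{Subgroups and coordinates}\label{section;coordinates}

From now on $K$ is nontrivial and simply connected.  When $\ti K$ is
semisimple this costs nothing, because we can pass to the universal covers
of $\ti K$ and of $[K,K]$.  Let $G$ and $\ti G$ be the complexified
groups.  Choose Borel subgroups with $f(\ti B)\subseteq B$ and maximal
tori with $f(\ti T)\subseteq T$.  We regard the unipotent radical $\ti N$
of $\ti B$ as a subgroup of the unipotent radical $N$ of $B$.  Let
$\Lambda^*$ be the weight lattice of $K$ and $\omega_i$ its fundamental
weights.  Write $\lambda=\sum_i\lambda_i\omega_i$ and
$\rho=\sum_i\omega_i$.  Put
$$
H=\sum_{\alpha\in R_+}\hgt\alpha,
$$
the sum of the heights of the positive roots.  For $\SU(\ell)$ this is
$\binom{\ell+1}3$.

\subsection{Modules as spaces of polynomials}

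Conjugation by $T$ grades the ring $\C[N]$.  Its piece $\C[N]_\beta$
consists of the functions with $F(tut\inv)=t^\beta F(u)$.  Let $E_i$ be a
root vector for the simple root $\alpha_i$, and let $\deg_iF$ be the degree
in $s$ of $F(\exp(sE_i)u)$.  Let $v_\lambda^*$ be a lowest weight vector of
$V_\lambda^*$.

\begin{lemma}\label{lemma;realize}
The map that sends $w\in V_\lambda$ to the function
$u\mapsto\langle v_\lambda^*,uw\rangle$ is an isomorphism
$$
V_\lambda\cong\{\,F\in\C[N]\mid\deg_iF\le\lambda_i\text{ for all $i$}\,\}.
$$
The group $N$ acts on the right-hand side by right translation, and
vectors of weight $\lambda-\beta$ correspond to elements of $\C[N]_\beta$.
\end{lemma}

This is standard.  It is the dual of the statement that $V_\lambda^*$ is
the quotient of $U(\lie n)$ by the left ideal generated by the
$E_i^{\lambda_i+1}$; see \cite[\S21.4]{Hu}.  We identify $V_\lambda$ with
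its image.  Then $V_\lambda V_\mu\subseteq V_{\lambda+\mu}$.

\subsection{Adapted coordinates}

Let $r=\dim\ti N$ and $d=\dim N/\ti N$.  Let $\gamma_1,\dots,\gamma_d$ be
the weights of $\ti T$ on $\lie n/\ti{\lie n}$.

\begin{lemma}\label{lemma;coordinates}
There are polynomial coordinates $x_1,\dots,x_r,y_1,\dots,y_d$ on $N$ with
the following properties.
\begin{enumerate}
\item\label{item;invariant}
The ring of right $\ti N$-invariants is $\C[y]$, and $y_j$ has degree
$\gamma_j$ under conjugation by $\ti T$.
\item\label{item;degree}
$\sum_j\deg_ix_j+\sum_j\deg_iy_j\le H$ for every $i$.
\item\label{item;total}
Every $F\in V_\lambda$ has total degree at most
$\hgt(\lambda-w_0\lambda)$ in these coordinates.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\lie n^k$ be the sum of the root spaces of height at least $k$.  A
subspace and a flag always have a common adapted basis.  So $\lie n$ has a
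basis $X_1,\dots,X_r,Y_1,\dots,Y_d$ of $\ti T$-weight vectors such that the
$X_j$ span $\ti{\lie n}$ and each $\lie n^k$ is spanned by a subset of the
basis.  We number the $Y_j$ so that $Y_j$ has weight $\gamma_j$.  For a
basis vector $Z$ let $h(Z)$ be the largest $k$ with $Z\in\lie n^k$.  Then
$\sum_Zh(Z)=H$.

Let $\zeta_Z(u)$ be the coefficient of $Z$ in $\log u$, and give it weight
$h(Z)$.  The $\zeta_Z$ with $h(Z)\le k$ span the annihilator of
$\lie n^{k+1}$.  Hence the polynomials of weight at most $k$ form the space
$\ca F_k=\bigoplus_{\hgt\beta\le k}\C[N]_\beta$.  Now put
$$
u=\exp\Bigl(\sum_jy_jY_j\Bigr)\exp\Bigl(\sum_jx_jX_j\Bigr),
$$
and let $z_Z$ be the parameter that multiplies $Z$, also of weight $h(Z)$.
We have $[\lie n^k,\lie n^l]\subseteq\lie n^{k+l}$.  By the
Campbell-Hausdorff formula, $\zeta_Z-z_Z$ is therefore a polynomial of
weight at most $h(Z)$ in the $z_{Z'}$ with $h(Z')<h(Z)$.  This substitution
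is triangular, and its inverse has the same form.  So the $z_Z$ are
coordinates, and they define the same filtration $\ca F_k$.

Property \eqref{item;invariant} is clear from the construction.
Differentiating along left translation by $\exp(sE_i)$ maps $\ca F_k$ into
$\ca F_{k-1}$.  Hence $\deg_iz_Z\le h(Z)$, which gives
\eqref{item;degree}.  Property \eqref{item;total} holds because
$V_\lambda\subseteq\ca F_{\hgt(\lambda-w_0\lambda)}$ and all weights $h(Z)$
are at least $1$.
\end{proof}

\subsection{The value semigroup}\label{subsection;semigroup}

For a nonzero $F\in\C[y]$ let $\lead F\in\N^d$ be its lexicographically
largest exponent.  Following Okounkov \cite{O1}, consider the semigroup
$$
\Gamma=\{\,(\lambda,\lead F)\mid
\text{$\lambda$ dominant, $0\ne F\in V_\lambda\cap\C[y]$}\,\}
\subseteq\Lambda^*\times\Z^d.
$$
Let $\ca C$ be the closed convex cone that it spans, and define a linear
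map by
$$
\pi(\lambda,a)=\Bigl(f^*\lambda-\sum_ja_j\gamma_j,\;\lambda\Bigr).
$$
The highest weight vectors for $\ti K$ in $V_\lambda$ are the weight
vectors in $V_\lambda\cap\C[y]$.  The dimension of a space of polynomials
equals its number of leading exponents.  Therefore
\begin{equation}\label{equation;count}
m(\xi)=\#\bigl(\Gamma\cap\pi\inv(\xi)\bigr).
\end{equation}

By Lemma \ref{lemma;coordinates}\eqref{item;total}, $\pi$ is proper on
$\ca C$.  So $\pi(\ca C)$ is the closed cone spanned by the support of $m$,
which is the moment cone $\Delta$; see \cite[\S1]{BS}.  By Lemma
\ref{lemma;coordinates}\eqref{item;degree},
\begin{equation}\label{equation;cube}
(H\rho,a)\in\Gamma\qquad\text{for all $a\in\{0,1\}^d$}.
\end{equation}
Also $(\omega_i,0)\in\Gamma$.  Thus $\Gamma$ generates
$\Lambda^*\times\Z^d$, and the support of $m$ generates the lattice
$$
L=\pi(\Lambda^*\times\Z^d)=\Bigl\{\,(\tlambda,\lambda)\Bigm|
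\lambda\in\Lambda^*,\ f^*\lambda-\tlambda\in\sum_j\Z\gamma_j\,\Bigr\}.
$$

\begin{remark}\label{remark;lattice}
The nonzero weights of $\lie g/\ti{\lie g}$ are among the $\pm\gamma_j$.  A
root of $\ti G$ whose root vector acts nontrivially on $\lie g/\ti{\lie g}$
is a difference of two weights of that module.  The kernel of the action is
an ideal of $\lie g$.  So if $\ti{\lie g}$ contains no nonzero ideal of
$\lie g$, then $\sum_j\Z\gamma_j$ is the projection of the root lattice of
$K$.  In that case $L$ expresses the familiar root lattice condition.
\end{remark}

\section{Main results}\label{section;main}

\subsection{Lattice points}

For $\xi\in L\otimes\R$ the fibre $Q(\xi)=\ca C\cap\pi\inv(\xi)$ is a
compact convex set, which is nonempty exactly when $\xi\in\Delta$.  Let
$P(\xi)$ be the number of its lattice points.

\begin{theorem}\label{theorem;lattice}
If $(\lambda,a)$ is a lattice point of $\ca C$, then
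$(\lambda+(H-1)\rho,a)\in\Gamma$.  Consequently, with
$\kappa=(H-1)(f^*\rho,\rho)$,
$$
m(\xi)\le P(\xi)\le m(\xi+\kappa)\qquad\text{for all $\xi\in L$}.
$$
\end{theorem}

The second assertion follows from the first and \eqref{equation;count}.
Some shift is unavoidable.  Kahle and Micha\l ek \cite{KaM} found a ray of
plethysm coefficients which does not count the lattice points in the
dilates of any rational polytope.  By Hermite reciprocity their example is
a branching multiplicity for $\SU(2)\to\SU(4)$.

\subsection{Volumes and holes}\label{subsection;volume}

Let $D=\dim\ker\pi$.  Let $v(\xi)$ be the $D$-dimensional volume of
$Q(\xi)$, normalized so that the lattice in $\ker\pi$ has covolume $1$.
Then $v$ is homogeneous of degree $D$.  Since $\ca C$ is a convex cone, we
have
\begin{equation}\label{equation;monotone}
v(\xi+\eta)\ge v(\xi)\qquad\text{for $\eta\in\Delta$},
\end{equation}
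and $v$ is log-concave by the Brunn-Minkowski inequality.

In this section $\ti K$ is semisimple and $n=\dim K$.  We measure weights
by the maximum norm in the bases of fundamental weights.  Put
$$
c=dn^2,\qquad M=2cH+H-1,\qquad
\sigma=\Bigl(Mf^*\rho-c\sum_j\gamma_j,\;M\rho\Bigr).
$$

\begin{theorem}\label{theorem;volume}
The point $\sigma$ lies in $\Delta\cap L$, and $|\sigma|\le n^7$.  For every
$\xi\in L$ the following hold.
\begin{enumerate}
\item\label{item;nohole}
If $\xi-\sigma\in\Delta$, then $m(\xi)\ne0$.
\item\label{item;squeeze}
$v(\xi-\sigma)\le m(\xi)\le v(\xi+\sigma)$.
\end{enumerate}
\end{theorem}

The \emph{depth} of a point of $\Delta$ is its distance to the boundary of
$\Delta$ in $L\otimes\R$.

\begin{corollary}\label{corollary;depth}
Let $0<\varepsilon\le1$, and let $\xi\in\Delta\cap L$ have depth at least
$n^7/\varepsilon$.  Then $m(\xi)\ne0$ and
$$
(1-\varepsilon)^Dv(\xi)\le m(\xi)\le(1+\varepsilon)^Dv(\xi).
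$$
\end{corollary}

\begin{proof}
The point $\eta=\varepsilon\xi-\sigma$ lies in $\Delta$.  We have
$\xi-\sigma=(1-\varepsilon)\xi+\eta$ and
$(1+\varepsilon)\xi=\xi+\sigma+\eta$.  Now apply Theorem
\ref{theorem;volume} and \eqref{equation;monotone}.
\end{proof}

In particular $v(\xi)=\lim_{k\to\infty}k^{-D}m(k\xi)$ for interior lattice
points $\xi$.  So in the interior of $\Delta$ the function $v$ is Heckman's
asymptotic multiplicity, and it does not depend on our choice of
coordinates.

\begin{corollary}\label{corollary;concave}
Let $0<t<1$, and suppose that $\xi_1$, $\xi_2$ and
$\xi=t\xi_1+(1-t)\xi_2$ lie in $L$.  Then
$$
m(\xi_1)^t\,m(\xi_2)^{1-t}\le m(\xi+2\sigma).
$$
\end{corollary}

\begin{proof}
The left-hand side is at most $v(\xi_1+\sigma)^tv(\xi_2+\sigma)^{1-t}$.
This is at most $v(\xi+\sigma)$, which is at most $m(\xi+2\sigma)$.
\end{proof}

\subsection{Kronecker coefficients}

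Let $g(\lambda,\mu,\nu)$ denote the Kronecker coefficient of three
partitions of the same size.  It is the multiplicity of
$V_\lambda\otimes V_\mu$ in $V_\nu$ for the tensor product map
$\GL(a)\times\GL(b)\to\GL(ab)$, so Theorem \ref{theorem;volume} applies to
it.  However, triples in which all three partitions have at most $\ell$
rows lie on a wall of the Weyl chamber of $\GL(\ell^2)$.  They need a
separate treatment.

Let $L_\ell$ be the lattice of triples of vectors in $\Z^\ell$ with equal
sums.  Let $\Delta_\ell$ be the closed cone spanned by the triples with
$g\ne0$.  It is the cone over the polytope of marginal spectra of pure
states in $\C^\ell\otimes\C^\ell\otimes\C^\ell$; see \cite{CHM}.  A volume
function $v$ for this cone is defined in Section \ref{subsection;tensor}.

\begin{theorem}\label{theorem;kronecker}
For every $\ell\ge2$ there is an explicit triple
$\sigma\in\Delta_\ell\cap L_\ell$ of partitions with $O(\ell^{10})$ boxes
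such that the following hold for all $\xi\in L_\ell$.
\begin{enumerate}
\item\label{item;knohole}
If $\xi-\sigma\in\Delta_\ell$, then $g(\xi)\ne0$.
\item\label{item;ksqueeze}
$v(\xi-\sigma)\le g(\xi)\le v(\xi+\sigma)$.
\end{enumerate}
Among the triples of size $k$ in $\Delta_\ell\cap L_\ell$, the proportion of
holes is $O(\ell^{11}/k)$.  The implied constants are absolute.
\end{theorem}

Corollaries \ref{corollary;depth} and \ref{corollary;concave} carry over
with the same proofs, with $|\sigma|$ in place of $n^7$.  The next theorem
shows what can happen on the boundary.

\begin{theorem}\label{theorem;universal}
Let $A$ be a matrix with entries $0$ and $1$, without zero rows or columns,
and let $e$ be its number of ones.  Let $b$ be a nonzero vector of
nonnegative integers with largest entry $u$.  Suppose that $Aw=b$ has a
nonnegative rational solution.  Then there are partitions $\lambda$, $\mu$,
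$\nu$ of size at most $64e^4u$, the first two with at most $4e$ rows, such
that for all $k\ge1$
$$
g(k\lambda,k\mu,k\nu)=\#\{\,w\ge0\text{ integral}\mid Aw=kb\,\}.
$$
\end{theorem}

\begin{corollary}\label{corollary;exponential}
For every $t\ge1$ there are partitions $\lambda$, $\mu$, $\nu$ of size
$O(t^4)$, the first two with $O(t)$ rows, such that $g(k\lambda,k\mu,k\nu)$
equals $1$ if $2^t$ divides $k$, and equals $0$ otherwise.
\end{corollary}

\begin{proof}
Take the equations $w_t=1$ and $w_t+\bar w_t=1$, and for $0\le j<t$
$$
w_j+\bar w_j=1,\qquad w'_j+\bar w_j=1,\qquad w_j+w'_j+\bar w_{j+1}=1.
$$
They have $e=7t+3$ and $u=1$.  They force $w'_j=w_j$ and $w_{j+1}=2w_j$.  So
there is a single solution, in which $w_j=2^{j-t}$.
\end{proof}

Thus every hole is removed by \emph{adding} a fixed triple of polynomial
size, whereas removing it by \emph{stretching} may take an exponential
factor.

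\section{The Frobenius trace}\label{section;frobenius}

Here we prove Theorems \ref{theorem;lattice} and \ref{theorem;volume}.  A
lattice point of $\ca C$ is approximately $1/p$ times a leading exponent,
for any large prime $p$.  Multiplying by a monomial of degree about $p$ in
each variable makes the approximation exact.  The trace then divides all
degrees by $p$, so the monomial leaves only a bounded shift behind.

\subsection{Extracting roots}

Let $\F$ be a finite field of characteristic $p$, and write
$\one=(1,\dots,1)$.  For a system of variables $z$ define
$$
\Tr_z\Bigl(\sum_ac_az^a\Bigr)=\sum_b(c_{pb+(p-1)\one})^{1/p}\,z^b.
$$
We use the following property of the Cartier operator
\cite[\S1.3]{BrK}.  On the rational forms of top degree of a smooth
variety over $\F$ there is an additive operator $\ca T$ satisfying
$\ca T(h^p\omega)=h\,\ca T(\omega)$.  For \emph{every} system $z$ of
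algebraically independent generators of the function field,
\begin{equation}\label{equation;cartier}
\ca T(h\,dz)=\Tr_z(h)\,dz\qquad\text{for $h\in\F[z]$}.
\end{equation}

By a \emph{reduction} of a finitely generated subring $R\subseteq\C$ we
mean a homomorphism from $R$ to a finite field.  Reductions exist in
arbitrarily large characteristic.

\begin{lemma}\label{lemma;lift}
Consider a finite system of inhomogeneous linear equations over $R$.  If it
is solvable after every reduction of sufficiently large characteristic,
then it is solvable over $\C$.
\end{lemma}

\begin{proof}
Otherwise $0=1$ is a linear combination of the equations.  Adjoin the
coefficients of that combination to $R$, and take a reduction of the larger
ring in large characteristic.  This gives a contradiction.
\end{proof}

\begin{lemma}\label{lemma;root}
Let $F\in R[y]$ have leading term $y^{a'}$.  Let $k\ge1$, $a\in\N^d$ and
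$0<\varepsilon\le\frac12$, and suppose that $|a'_j/k-a_j|\le\varepsilon$
for all $j$.  For a reduction of characteristic $p$ put
\begin{equation}\label{equation;h}
b=pa+(p-1)\one-\lfloor p/k\rfloor a',\qquad
h=F^{\lfloor p/k\rfloor}\,y^b\,(x_1\cdots x_r)^{p-1}.
\end{equation}
If $p$ is large enough, then $0\le b_j\le(1+2\varepsilon)p$ for all $j$.
Moreover $\Tr_{x,y}(h)$ is a polynomial in $y$ alone, with leading term
$y^a$ and total degree at most $\deg F+2d$.
\end{lemma}

\begin{proof}
We have $|b_j-p|\le\varepsilon p+a'_j+1$, which is at most $2\varepsilon p$
for large $p$.  Every monomial of $h$ has exponent $(p-1)\one$ in $x$, so
the trace does not involve $x$.  The leading term of
$F^{\lfloor p/k\rfloor}y^b$ is $y^{pa+(p-1)\one}$, and the map
$a\mapsto pa+(p-1)\one$ preserves the order.  So the trace has leading term
$y^a$.  Finally $h$ has degree at most $p(\deg F+2d)$ in $y$.
\end{proof}

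\subsection{Proof of Theorem \ref{theorem;lattice}}

Let $(\lambda,a)$ be a lattice point of $\ca C$, and put
$\varepsilon=1/(4H+2)$.  Since $\Gamma$ is a semigroup, the points
$(\lambda',a')/k$ with $(\lambda',a')\in\Gamma$ and $k\ge1$ are dense in
$\ca C$.  Choose one whose coordinates are all within $\varepsilon$ of those
of $(\lambda,a)$.  Let $F\in V_{\lambda'}\cap\C[y]$ have leading term
$y^{a'}$.  Then $\deg_iF\le k(\lambda_i+\varepsilon)$.

For each $i$ we have $N=\exp(\C E_i)\times N_i$ as a variety, where the Lie
algebra of $N_i$ is the sum of the other positive root spaces.  This gives
polynomial coordinates $z^{(i)}$ on $N$ in which $\deg_i$ is the degree in
the first variable.  Let $R$ be generated by the coefficients of $F$, of
the substitutions that express $(x,y)$ in terms of each $z^{(i)}$, and of
their inverses.  After a reduction, $z^{(i)}$ is still a coordinate system.
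We go on writing $\deg_i$ for the degree in its first variable.  Reduction
does not increase these degrees.

We seek a polynomial $F'$ in $y$ such that
\begin{equation}\label{equation;system}
\begin{gathered}
\deg F'\le\deg F+2d,\qquad\text{$F'$ has leading term $y^a$},\\
\deg_iF'\le\lambda_i+H-1\quad\text{for all $i$}.
\end{gathered}
\end{equation}
This is a finite system of linear equations over $R$ for the coefficients
of $F'$.  A complex solution proves the theorem, by Lemma
\ref{lemma;realize}.  By Lemma \ref{lemma;lift} it is enough to solve the
system after a reduction of large characteristic $p$.

Take $h$ as in \eqref{equation;h} and put $F'=\Tr_{x,y}(h)$.  Lemma
\ref{lemma;root} gives the first two conditions in
\eqref{equation;system}.  By the same lemma and Lemma
\ref{lemma;coordinates}\eqref{item;degree},
$$
\deg_ih\le p(\lambda_i+\varepsilon)+(1+2\varepsilon)pH
=p\bigl(\lambda_i+H+\tfrac12\bigr).
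$$
The Jacobian of a polynomial automorphism is a nonzero constant.  So
\eqref{equation;cartier} shows that $F'$ is a constant multiple of
$\Tr_{z^{(i)}}(h)$.  From the definition of the trace we obtain
$$
\deg_iF'\le\frac{\deg_ih-(p-1)}p\le\lambda_i+H-\frac12+\frac1p.
$$
The left-hand side is an integer and $p>2$.  This gives the third condition
and finishes the proof.\qed

\subsection{Proof of Theorem \ref{theorem;volume}}

We first compare lattice points with volumes.  All norms below are maximum
norms.

\begin{lemma}\label{lemma;round}
Let $\ca C\subseteq\R^q$ be a closed convex cone.  Let $\pi\colon\Z^q\to L$
be a surjection onto a lattice whose linear extension is proper on $\ca C$.
Let $E\subseteq\R^q$ be its kernel, and define $Q$, $P$ and $v$ as in
Section \ref{section;main}.  Suppose that $c\ge0$ and $s\in\Z^q$ satisfy the
following conditions.
\begin{enumerate}
\item\label{item;cover}
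Every point of $E$ is within distance $c$ of $E\cap\Z^q$.
\item\label{item;box}
$s+u\in\ca C$ for all $u\in E$ with $|u|\le c$.
\end{enumerate}
Then $v(\xi-\pi s)\le P(\xi)\le v(\xi+\pi s)$ for all $\xi\in L$.  Moreover
$P(\xi)\ge1$ if $\xi-\pi s\in\pi(\ca C)$.
\end{lemma}

\begin{proof}
By \eqref{item;cover} there is a measurable fundamental domain $\Pi$ for
$E\cap\Z^q$ inside the ball of radius $c$ in $E$.  The fibre
$\pi\inv(\xi)$ is tiled by the sets $a+\Pi$, where $a$ runs over its lattice
points.

If $a\in Q(\xi)$, then $a+s+\Pi\subseteq Q(\xi+\pi s)$ by \eqref{item;box}.
This gives the upper bound.  If $a_0\in Q(\xi-\pi s)$, write $a_0+s=a+u$
with $a$ a lattice point and $u\in\Pi$.  Then $a=a_0+(s-u)$ lies in
$Q(\xi)$.  So $Q(\xi-\pi s)+s$ is covered by the $P(\xi)$ tiles that belong
to lattice points of $Q(\xi)$.  This gives the other two assertions.
\end{proof}

For the map $\pi$ of Section \ref{subsection;semigroup}, $E$ is the kernel
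of $\gamma(a)=\sum_ja_j\gamma_j$.  The next lemma is the only place where
semisimplicity is needed in an essential way.

\begin{lemma}\label{lemma;relation}
If $\ti K$ is semisimple, then every $a\in\R^d$ with $\gamma(a)=0$ is within
distance $dn^2$ of an integral vector with the same property.
\end{lemma}

\begin{proof}
Let $\ti\alpha_k$ run over the simple roots of those simple factors of
$\ti{\lie g}$ that act nontrivially on $\lie g/\ti{\lie g}$.  By Remark
\ref{remark;lattice}, $\ti\alpha_k=\gamma(e_k)$ for some $e_k\in\Z^d$ with
$|e_k|\le2$.

Each $\gamma_j$ is a weight of an irreducible summand $U$ of
$\lie g/\ti{\lie g}$.  Let $\mu$ be the highest weight of $U$ and let
$n_j=\dim U$, so that $n_j\le n$.  Write $\gamma_j=\sum_kq_{jk}\ti\alpha_k$.
The weights of $U$ are congruent modulo the root lattice and their sum is
zero.  Hence $n_jq_{jk}\in\Z$.

In the basis of simple roots, $\mu$ has nonnegative coordinates and
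$\ti w_0\mu$ has nonpositive coordinates.  Those of $\gamma_j$ lie in
between.  Every height between those of $\ti w_0\mu$ and $\mu$, in steps of
$1$, is taken by some weight of $U$.  Therefore
$$
\sum_k|q_{jk}|\le\hgt(\mu-\ti w_0\mu)\le n-1.
$$

Let $\epsilon_j$ be the standard basis of $\Z^d$, and put
$b_j=\epsilon_j-\sum_kq_{jk}e_k$.  Then $\gamma(b_j)=0$, the vector $n_jb_j$
is integral, and $|b_j|\le2n$.  If $\gamma(a)=0$, then $\sum_ja_jq_{jk}=0$
for all $k$, and so $a=\sum_ja_jb_j$.  In this sum replace each $a_j$ by the
nearest multiple of $n_j$.  The result is integral, and the error is at most
$d\cdot(n/2)\cdot2n$.
\end{proof}

We now finish the proof of Theorem \ref{theorem;volume}.  By
\eqref{equation;cube} and convexity, $\ca C$ contains
$\{2cH\rho\}\times[0,2c]^d$.  So Lemma \ref{lemma;round} applies with
$c=dn^2$ and $s=(2cH\rho,c\one)$.  We have $\sigma=\kappa+\pi s$, and both
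summands lie in $\Delta\cap L$.  Theorem \ref{theorem;lattice} and
\eqref{equation;monotone} give
\begin{equation}\label{equation;chain}
v(\xi-\sigma)\le P(\xi-\kappa)\le m(\xi)\le P(\xi)\le v(\xi+\pi s)
\le v(\xi+\sigma).
\end{equation}
If $\xi-\sigma\in\Delta$, then $P(\xi-\kappa)\ge1$, and hence $m(\xi)\ge1$.

It remains to bound $\sigma$.  Both $d$ and $\#R_+$ are at most $n/2$.
Hence $H\le n^2/4$, $c\le n^3/2$ and $M\le n^5/2$.  The projection of a root
of $K$ is a weight of the $n$-dimensional $\ti K$-module $\lie g$, so it has
norm at most $n$.  Thus $|f^*\rho|\le n^2/4$ and
$|\sum_j\gamma_j|\le n^2/2$.  The first component of $\sigma$ therefore has
norm at most $n^7/8+n^5/4$, and $|\sigma|\le n^7$.\qed

\section{Examples}\label{section;examples}

\subsection{Tensors of order three}\label{subsection;tensor}

In this section we prove Theorem \ref{theorem;kronecker}.  The argument
follows Section \ref{section;frobenius}, except that the coordinates now
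have a denominator.

Let $V$ be the space of $\ell\times\ell\times\ell$ arrays $z=(z_{ijk})$.  We
view an array as a list of matrices $z_1,\dots,z_\ell$.  Let $U$ be the
group of triples $(u_1,u_2,u_3)$ of lower unitriangular matrices, acting by
$$
(u\cdot z)_i=\sum_{i'}(u_1)_{ii'}\,u_2\,z_{i'}\,u_3^{\mathsf T}.
$$
Give $z_{ijk}$ the multidegree $(e_i,e_j,e_k)\in L_\ell$, where the $e_i$
are the standard basis vectors.  By Schur-Weyl duality, $g(\xi)$ is the
dimension of the part of multidegree $\xi$ of the ring $\C[z]^U$.

\emph{Step}~1: coordinates.  Let $\Sigma\subseteq V$ be the subspace of
arrays $y$ with $y_{1jk}=0$ for $j\ne k$ and $y_{ijj}=0$ for $j<i$.  Let
$y_1,\dots,y_d$ denote its remaining entries, in any order.  Let
$x_1,\dots,x_r$ be the entries of $u\in U$ below the diagonals.  Then
$r+d=\ell^3$.

The equation $z=u\cdot y$ is solved by two Gaussian eliminations.  The first
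slice of $y$ is diagonal, so the triangular factorization of the matrix
$z_1$ determines $u_2$ and $u_3$.  Let $\delta_1$ be the product of the
leading principal minors of $z_1$.  The entries of $\delta_1u_2^{\pm1}$ and
$\delta_1u_3^{\pm1}$ are polynomials in $z$.

Next, form the matrix $S$ whose $i$-th row is the diagonal of
$u_2\inv z_i(u_3^{\mathsf T})\inv$.  It is the product of $u_1$ and the
upper triangular matrix $(y_{ijj})$, so it determines $u_1$.  Let $\delta_2$
be the product of the leading principal minors of the polynomial matrix
$\delta_1^2S$.  The entries of $\delta_2u_1^{\pm1}$ are polynomials in $z$.

Put $\delta=\delta_1^2\delta_2$.  Then $\deg\delta=O(\ell^4)$, and
\begin{equation}\label{equation;denominator}
\Z[z]\subseteq\Z[x,y],\qquad\delta x_j\in\Z[z],\qquad\delta y_j\in\Z[z].
\end{equation}
All the minors just used are monomials in $y$, so $\delta=y^t$ for some
$t\in\N^d$.  The invariant ring is $\C[z]^U=\C[z]\cap\C[y]$.

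Define the Jacobian $J$ by $dz=J\,dx\,dy$.  The group $U$ preserves both
$dz$ and $dx$, so $J$ depends on $y$ alone.  Since $z$ is linear in $y$, the
polynomial $J$ is homogeneous of degree $r$.  Hence $\delta^rJ\in\Z[z]$.

Let $\Gamma\subseteq\N^d$ be the set of leading exponents of $\C[z]^U$, and
let $\ca C$ be its closed convex cone.  Let $\pi\colon\Z^d\to L_\ell$ be the
multidegree.  Then $g(\xi)=\#(\Gamma\cap\pi\inv(\xi))$ and
$\pi(\ca C)=\Delta_\ell$.  Define $Q$, $P$ and $v$ as before.

\emph{Step}~2: we claim that $a+4\ell^3t\in\Gamma$ for every lattice point
$a\in\ca C$.  Choose $F\in\C[z]^U$ and $k$ as in Lemma \ref{lemma;root},
with $\varepsilon=\frac12$.  We seek a polynomial in $z$, of degree at most
$\deg F+2d+4\ell^3\deg\delta$, which does not involve $x$ when written in
terms of $(x,y)$, and which has leading term $y^{a+4\ell^3t}$.  This is a
finite linear system.  So by Lemma \ref{lemma;lift} we may work over a field
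$\F$ of large characteristic $p$, where \eqref{equation;denominator}
persists and $J\ne0$.

Take $h$ as in \eqref{equation;h}, and put $F'=\Tr_{x,y}(h)$.  The exponents
of the monomial factor of $h$ are at most $2p$.  By
\eqref{equation;denominator}, $\delta^{2p\ell^3}h$ therefore lies in
$\F[z]$, and the form $\delta^{2\ell^3}dx\,dy$ is regular on $V$.  So
$\delta^{3p\ell^3}h\,dx\,dy$ is regular on $V$.  By
\eqref{equation;cartier} in the coordinates $z$, its image under $\ca T$ is
regular as well.  In the coordinates $(x,y)$ this image is
$$
\delta^{3\ell^3}F'\,dx\,dy=\delta^{3\ell^3}F'J\inv\,dz.
$$
Thus $\delta^{3\ell^3}F'J\inv\in\F[z]$.  Multiplying by $\delta^{\ell^3}J$,
which lies in $\F[z]$, we find that $\delta^{4\ell^3}F'\in\F[z]$.  Its
degree in $z$ equals its degree in $y$.  By Lemma \ref{lemma;root} it solves
the system.  This proves the claim, and it follows that
$$
g(\xi)\le P(\xi)\le g(\xi+\kappa),\qquad\text{where $\kappa=4\ell^3\pi(t)$}.
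$$

\emph{Step}~3: rounding.  Let $\epsilon_{ijk}$ be the basis vector of $\Z^d$
that belongs to the entry $y_{ijk}$.  The $3\ell-2$ entries $y_{i\ell\ell}$,
$y_{2j\ell}$ and $y_{2\ell k}$ are all among the coordinates of $\Sigma$.
Their multidegrees $\eta_1,\dots,\eta_{3\ell-2}$ form a basis of $L_\ell$.
In particular $\pi$ is surjective.  The vectors
$$
b_{ijk}=\epsilon_{ijk}-\epsilon_{i\ell\ell}-\epsilon_{2j\ell}
-\epsilon_{2\ell k}+2\epsilon_{2\ell\ell}
$$
lie in $\ker\pi$ and have norm at most $3$.  If $a\in\ker\pi$, then
$a-\sum a_{ijk}b_{ijk}$ lies in $\ker\pi$ and is supported on those
$3\ell-2$ entries, so it vanishes.  Rounding the $a_{ijk}$ shows that Lemma
\ref{lemma;round}\eqref{item;cover} holds with $c=2d$.

By \eqref{equation;denominator}, $dt+\{0,1\}^d\subseteq\Gamma$.  So Lemma
\ref{lemma;round}\eqref{item;box} holds with $s=2cdt+c\one$.  Put
$\sigma=\kappa+\pi s$.  Its size is
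$$
k_0=(4\ell^3+4d^2)\deg\delta+2d^2=O(\ell^{10}).
$$
Assertions \eqref{item;knohole} and \eqref{item;ksqueeze} now follow as in
\eqref{equation;chain}.

\emph{Step}~4: counting holes.  Let $\Phi(k)$ be the number of points of size
$k$ in $\Delta_\ell\cap L_\ell$.  We apply Lemma \ref{lemma;round} to the
cone $\Delta_\ell$, with coordinates given by the basis $\eta_i$, and to the
size map $L_\ell\to\Z$.  The size is the sum of the coordinates.  Rounding
partial sums shows that we may take $c=1$.  We may take
$s=2d\,\pi(t)+\sum_i\eta_i$, whose size is $k_1=O(\ell^7)$.  So there is a
constant $v_0>0$ such that, for $k\ge k_1$,
$$
v_0(k-k_1)^{3\ell-3}\le\Phi(k)\le v_0(k+k_1)^{3\ell-3}.
$$
By \eqref{item;knohole}, at least $\Phi(k-k_0)$ of the points of size $k$ are
not holes.  For $k\ge k_0+k_1$ their proportion is at least
$$
\Bigl(\frac{k-k_0-k_1}{k+k_1}\Bigr)^{3\ell-3}
\ge1-\frac{3\ell(k_0+2k_1)}k.
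$$
For smaller $k$ the right-hand side is negative and there is nothing to
prove.\qed

\subsection{Integer programs}

In this section we prove Theorem \ref{theorem;universal}.  We use faces of
the Kronecker cone on which the coefficients are weight multiplicities.
Such faces go back to Manivel \cite{Ma}.  Tomography problems were related
to Kronecker coefficients in \cite{IMW}, and our encoding is similar in
spirit to that of De Loera and Onn \cite{DO}.  What we need in addition is
compatibility with stretching.

Let $\ca R$ and $\ca S$ be finite sets of real numbers, which label rows and
columns.  The \emph{level} of a cell $(r,s)\in\ca R\times\ca S$ is $r+s$.
Let $c_1>\dots>c_q$ be the levels that occur.  A \emph{table} assigns a
nonnegative number to each cell.

\begin{lemma}\label{lemma;table}
Prescribe nonnegative integral row sums, column sums and level sums, the
last being at most $u$.  Suppose that some rational table has these sums.
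Then there are partitions $\lambda$, $\mu$, $\nu$ of size at most
$(\#\ca R\cdot\#\ca S)^2u$ with the following properties.  The first two have
at most $\#\ca R$ and $\#\ca S$ rows.  For every $k\ge1$, the coefficient
$g(k\lambda,k\mu,k\nu)$ is the number of integral tables with $k$ times the
prescribed sums.
\end{lemma}

\begin{proof}
Order the standard bases of $\C^{\ca R}$ and $\C^{\ca S}$ by decreasing
label.  Let $\tau$ be the element of the Lie algebra of
$\GL(\C^{\ca R})\times\GL(\C^{\ca S})$ whose diagonal entries are the labels.
It acts on $\C^{\ca R}\otimes\C^{\ca S}$ with eigenvalues $c_j$.  Let $W_j$
be the eigenspaces.

Let $n_j$ be the prescribed sum for the level $c_j$, and put
$\beta_j=(q-j)u$.  Let $\nu$ be the concatenation of the blocks
$(\beta_j+n_j,\beta_j,\dots,\beta_j)$ of lengths $\dim W_j$.  This is a
partition, with parts at most $qu$.  The eigenspace for the largest
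eigenvalue of $\tau$ in $V_{k\nu}(\C^{\ca R}\otimes\C^{\ca S})$ is the
irreducible module of $\prod_j\GL(W_j)$ with highest weight $k\nu$.  That
module is
\begin{equation}\label{equation;top}
\bigotimes_j(\det W_j)^{k\beta_j}\otimes S^{kn_j}W_j.
\end{equation}
The positive root vectors of $\GL(\C^{\ca R})\times\GL(\C^{\ca S})$ raise
the eigenvalue of $\tau$, so they annihilate \eqref{equation;top}.

Define $\lambda_r$ to be the prescribed sum for the row $r$, plus $\beta_j$
for each cell of level $c_j$ in that row.  Define $\mu_s$ in the same way
from the columns.  Because a rational table exists, $\lambda$, $\mu$ and
$\nu$ have the same size, and the value of $(k\lambda,k\mu)$ on $\tau$ is
the largest eigenvalue.  So the whole weight space of $(k\lambda,k\mu)$ in
$V_{k\nu}$ lies in \eqref{equation;top} and consists of highest weight
vectors.  Its monomial basis is indexed by the integral tables.  It is
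nonzero for some $k$, and therefore $\lambda$ and $\mu$ are partitions.
\end{proof}

It remains to encode the system $Aw=b$ by tables.  Choose real numbers
$a_i$ and $a'_i$ for each equation $i$, and $t_w$ for each unknown $w$, all
linearly independent over $\Q$.  Let $\ca R$ consist of the $\pm a_i$ and
$\pm a'_i$.

Fix an unknown $w$.  Suppose that it appears in the equations
$i_1,\dots,i_h$.  Define a sequence of period $4h$ by
$$
(r_1,\dots,r_{2h})=(a_{i_1},a'_{i_1},\dots,a_{i_h},a'_{i_h}),\qquad
r_{l+2h}=-r_l.
$$
Put
$$
s_l=t_w+r_1-r_2+\dots+(-1)^{l-1}r_l.
$$
This sequence also has period $4h$.  The numbers $s_l$ with $l$ even, for
all unknowns $w$, form the set of columns $\ca S$.  We call the $s_l$ with
$l$ odd the \emph{active} levels.

Any $2h$ consecutive terms of $(r_l)$ are linearly independent.  If
$l\not\equiv l'\pmod{4h}$, then $s_l-s_{l'}$ is a signed sum of the terms in
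the shorter arc between $l$ and $l'$.  So it is nonzero, and it can belong
to $\ca R$ only if $l'\equiv l\pm1$.  Numbers that come from different
unknowns are distinct, and their difference is never in $\ca R$.

It follows that the cells of active level are exactly the following.  For
each $w$ and each $l$ modulo $4h$ there is one cell, namely $(r_l,s_{l-1})$
if $l$ is odd and $(r_l,s_l)$ if $l$ is even.  The cells numbered $l$ and
$l+1$ share the column $s_l$ if $l$ is even, and they share the level $s_l$
if $l$ is odd.  That column or level contains no other cell of active level.

Now prescribe the sum $u$ for every column and every active level, and the
sum $0$ for the other levels.  Prescribe the sum $b_i$ for the rows
$\pm a_i$.  For the rows $\pm a'_i$ prescribe $e_iu-b_i$, where $e_i$ is the
number of unknowns in equation $i$.

Consider a table with $k$ times these sums.  The column and level conditions
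say that the entries around the cycle of an unknown alternate between some
value $w$, at odd $l$, and $ku-w$, at even $l$.  The row conditions then say
precisely that $Aw=kb$.  Every nonnegative solution of this system has
entries at most $ku$.  So tables correspond bijectively to nonnegative
solutions, and integral tables to integral solutions.  Since
$\#\ca R\le4e$ and $\#\ca S=2e$, Lemma \ref{lemma;table} finishes the
proof.\qed

\appendix

\section{Notation}\label{section;notation}

\begin{tabbing}
\indent \= $\ca C$; $Q(\xi)$; $P(\xi)$\qquad \= \kill
\> $K$; $G$; $N$ \> compact group; complexification; maximal unipotent
subgroup\\
\> $n$; $H$ \> dimension of $K$; sum of the heights of the positive roots\\
\> $m(\xi)$; $g(\xi)$ \> branching multiplicity; Kronecker coefficient\\
\> $\Delta$; $L$ \> moment cone; lattice generated by the support of $m$\\
\> $\deg_i$ \> degree along the $i$-th simple root subgroup\\
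\> $x$; $y$ \> coordinates along the orbits; invariant coordinates\\
\> $\gamma_j$ \> weights of $\lie n/\ti{\lie n}$\\
\> $\Gamma$; $\pi$ \> value semigroup; its projection to $L$\\
\> $\ca C$; $Q(\xi)$ \> closed cone of $\Gamma$; its fibre over $\xi$\\
\> $P(\xi)$; $v(\xi)$ \> number of lattice points of $Q(\xi)$; its volume\\
\> $\kappa$; $\sigma$ \> shift for lattice points; shift for volumes\\
\> $\Tr_z$; $\ca T$ \> Frobenius trace in the variables $z$; Cartier
operator
\end{tabbing}

A tilde marks the corresponding object for the group $\ti K$.

\end{document}
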